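# Future stability of plane-wave vacuum cosmologies

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a self-similar vacuum plane wave of Bianchi type IV, VI$_h$ or VII$_h$ is future nonlinearly stable whenever both of its transverse expansion exponents have real part at least $1/2$. The perturbations are small in an unweighted Sobolev space and have no symmetry. Their developments are future causally geodesically complete and converge to the plane wave at a polynomial rate. The result covers every Lukash universe with shear parameter $\Sigma^2\le 1/4$, however large its normalized Weyl curvature. Below the threshold we prove linear instability. The proof combines a decay estimate that loses derivatives with a hierarchy of higher-order norms that may grow polynomially in time.

## 1. Introduction

### 1.1. The Bianchi plane waves

We study the Einstein vacuum equations $\operatorname{Ric}(g)=0$ near the metrics
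$$
\bar g=-dt^2+t^2dx^2+\big|(te^x)^A\,dy\big|^2,\qquad t>0,\quad x\in\mathbb R,\quad y\in\mathbb R^2. \tag{1.1}
$$
Here $A$ is a real $2\times2$ matrix with symmetric part $S$. The metric is Ricci flat exactly when
$$
\operatorname{tr}S=\operatorname{tr}S^2=:2r. \tag{1.2}
$$
We assume this throughout, with $0<r\le1$, and we write $\lambda_-\le\lambda_+$ for the real parts of the eigenvalues of $A$.

Each of these metrics is both a plane gravitational wave and a self-similar, spatially homogeneous cosmology. The choice $A=I$ gives the flat Milne universe. Non-real eigenvalues give the *Lukash solutions*, of Bianchi type VII$_h$ [11]. Distinct real eigenvalues give type VI$_h$, and a Jordan block gives type IV.

These solutions describe the late stages of open homogeneous universes. Collins and Hawking [10] showed that general models of type VII$_h$, the widest Bianchi class containing the open Friedmann universe, do not become isotropic. The plane waves were subsequently found to attract open sets of class B models [17, 14], also in the presence of a tilted fluid [9]. Those results concern ordinary differential equations. They raise the following question: *do the plane waves remain attractors when the perturbation has no symmetry?*

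As far as we know, this question has been studied only at the linearized level. Barrow and Tsagas [6] examined particular classes of perturbations of the Lukash solutions and found that growth becomes more likely as the shear increases. Hervik and Coley [13] argued that all Lukash solutions are unstable to generic inhomogeneous perturbations; see Remark 1.4.

Nonlinear theorems are available in the flat case. Andersson and Moncrief [4] proved future stability for compact quotients of the Milne universe, and Wang and Yuan [18] proved it for the open Milne universe under Sobolev perturbations. Choquet-Bruhat and Moncrief [7] obtained future complete vacuum cosmologies under a $U(1)$ symmetry. Outside general relativity, large plane waves have been studied by Abbrescia and Wong [1] for the membrane equation, and by Anderson and Zbarsky [3] for semilinear systems. We know of no earlier future stability theorem without symmetry for a non-flat member of the family (1.1).

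### 1.2. The main result and its discussion

The answer depends only on $\lambda_-$. The precise statements are Theorem 5.1 and Proposition 4.4.

**Theorem 1.1.** *Let $A$ satisfy (1.2).*

1. *Suppose $\lambda_-\ge\frac12$. Consider vacuum initial data on $\mathbb R^3$ that are sufficiently close, in a Sobolev space of sufficiently high order, to the data of $\bar g$ at $t=1$. Their maximal development is future causally geodesically complete, and it converges to $\bar g$ at a polynomial rate in scale-invariant norms.*
2. *Suppose $\lambda_-<\frac12$. Then the linearized vacuum equations have a smooth solution with compactly supported Cauchy data which, in every gauge, has an unbounded scale-invariant derivative.*

**Remark 1.2** (The Lukash family). For the Lukash solutions $\lambda_\pm=r$, and the Hubble-normalized shear is $\Sigma^2=(1-r)/(1+2r)$. The stable range is therefore $\Sigma^2\le\frac14$, for every group parameter $h>0$. In this range we obtain the rate $t^{-\delta}$ for every $\delta<1$. The normalized Weyl curvature can be arbitrarily large, by (2.4), so these backgrounds need not be close to the Milne universe.

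**Remark 1.3** (The perturbations). As in [18], the perturbations lie in unweighted $L^2$-based Sobolev spaces on the noncompact initial slice. The constraint equations have many such solutions: by Proposition A.1, every smooth Sobolev solution of the linearized constraints is tangent to a curve of exact ones. We have not tried to minimize the number of derivatives.

**Remark 1.4** (Comparison with [13]). Hervik and Coley trace their instability to the growth of the normalized frame in comoving coordinates, which is the factor $tu^{-A}$ in (2.2) below. They use gauges without shift and expand in modes periodic in $y$. Such modes are not square integrable, so Theorem 1.1 does not cover them. It does show that, for $\lambda_-\ge\frac12$, the growth of the frame causes no instability under Sobolev perturbations.

**Remark 1.5** (The threshold). In the null coordinates of Section 2, a null geodesic with transverse momentum $p$ satisfies $dv/du\propto|u^{-A^T}p|^2$. If $\lambda_-<\frac12$, then $v$, and with it the scale-invariant frequency, typically grows like a power of $u$. This is the origin of part 2, which is a linear statement about sufficiently high derivatives. The value $r=\frac12$ also appears in [6], as the threshold for the growth of vorticity in a test dust.

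The main difficulty is that, in scale-invariant variables, the shear and curvature of the background are neither small nor decaying. In wave gauge they produce a large linear coupling between the components of the perturbation. This coupling is triangular in a null frame. However, scalar wave estimates then give only a bound that allows growth like $t$.

To obtain decay we use the gauge condition. It shows that the source for each of the two lowest groups of components is a sum of a derivative along the parallel null vector and transverse derivatives. Both kinds of derivative can be moved past the solution operator, which improves the weights. This step is modelled on the classical derivation of the quadrupole formula from conservation of the source.

The decay estimate loses derivatives, so it cannot close a quasilinear argument alone. We therefore let the top-order energy grow, with each additional derivative costing a fixed power $t^\nu$. A polynomially growing hierarchy of this kind was used near plane waves in [1]. Here $\nu$ turns out to be smaller than the decay rate. We can then descend from the top order, in the manner of Christodoulou's descent scheme [8], until the growth rate no longer depends on the order. Finally we interpolate between growing high norms and decaying low norms, a device familiar from Klainerman's work [15].

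### 1.3. Outline of the paper

Section 2 describes the background and the perturbation equations. Section 3 proves weighted estimates for scalar equations. Section 4 treats the linearized Einstein equations and proves part 2 of Theorem 1.1. Section 5 states the nonlinear theorem and derives the top-order energy estimate, and Section 6 closes the bootstrap. The appendices contain an elementary inequality, the construction of initial data, and a list of symbols.

## 2. The background spacetime

We use two frames. The first is invariant under a transitive group of homotheties and defines our norms. The second makes the linearized equations triangular.

### 2.1. Two frames

Set
$$
\tau=\log t,\qquad u=te^x,\qquad v=\tfrac12te^{-x},
$$
so that $t^2=2uv$ and $\bar g=-2\,du\,dv+|u^Ady|^2$. Indices $i,j$ run over $\{1,2\}$ and $a,b$ over $\{1,2,3\}$. Repeated indices are summed.

Let $\Omega=A-S$, $\kappa=\Omega_{12}$ and $d=\sqrt{r(1-r)}$. The eigenvalues of $S$ are $r\pm d$, and those of $A$ are $r\pm\sqrt{d^2-\kappa^2}$. Since $\lambda_++\lambda_-=2r\le2$,
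$$
\lambda_-\ge\tfrac12\quad\Longrightarrow\quad r\ge\tfrac12,\qquad S\ge0,\qquad \lambda_+\le2r-\tfrac12\le r+\lambda_-. \tag{2.1}
$$

**The invariant frame.** Define
$$
X_0=\partial_\tau,\qquad X_i=t\,(u^{-A})_{ji}\,\partial_{y^j},\qquad X_3=\partial_x. \tag{2.2}
$$
The nonzero brackets are $[X_0,X_i]=(I-A)_{ji}X_j$ and $[X_3,X_i]=-A_{ji}X_j$. The frame $t^{-1}X_\mu$ is orthonormal for $\bar g$. Its connection coefficients are constants times $t^{-1}$, and its curvature components are constants times $t^{-2}$.

Whenever we take a norm of a tensor, or apply $X_\mu$ to it, we mean its components in this orthonormal frame.

On the slices $\Sigma_\tau$ of constant $\tau$ we use the measure $dV=t^{-2}u^{2r}\,dx\,dy$. The space $H^n$ is defined by words of length at most $n$ in $X_1,X_2,X_3$. With words $X^I$ in all four fields, and for a given $\tau_*\ge1$, put
$$
\|f(\tau)\|_n=\sum_{|I|\le n}\|X^If\|_{L^2(\Sigma_\tau)},\qquad
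\|f\|_{\delta,n}^2=\int_0^{\tau_*}e^{2\delta\tau}\|f(\tau)\|_n^2\,d\tau .
$$
Implicit constants never depend on $\tau_*$.

The maps $(u,v,y)\mapsto(cu,\,c'v,\,\sqrt{cc'}\,c^{-A}y+y_0)$, with $c,c'>0$, act transitively and preserve every $X_\mu$. By localization, the Sobolev, Gagliardo–Nirenberg, Moser and Gårding inequalities therefore hold with uniform constants on the slices and on slabs of unit length in $\tau$.

**The null frame.** Put
$$
E_i=(u^{-A}u^{\Omega})_{ji}\,\partial_{y^j},\qquad \chi=u^{-1}\,u^{-\Omega}Su^{\Omega}.
$$
The $E_i$ are obtained from the $t^{-1}X_i$ by the rotation $u^\Omega$. The only nonzero brackets of $(\partial_u,\partial_v,E_1,E_2)$ are $[E_i,\partial_u]=\chi_{ij}E_j$. Hence the only nonzero covariant derivatives within this frame are
$$
\nabla_{E_i}\partial_u=\chi_{ij}E_j,\qquad \nabla_{E_i}E_j=\chi_{ij}\partial_v. \tag{2.3}
$$
In particular $\partial_v$ is parallel. Up to symmetries, the only curvature components are
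$$
\bar R_{uiuj}=-(\partial_u\chi+\chi^2)_{ij},\quad\text{with eigenvalues}\quad\pm u^{-2}d\sqrt{(2r-1)^2+4\kappa^2}. \tag{2.4}
$$

The *boost weight* of a covariant component in this frame is its number of indices $u$ minus its number of indices $v$. For a symmetric 2-tensor $k$ we group the components by boost weight:
$$
k^{(-2)}=k_{vv},\quad k^{(-1)}=(k_{vj}),\quad k^{(0)}=(k_{ij},k_{uv}),\quad k^{(1)}=(k_{uj}),\quad k^{(2)}=k_{uu},
$$
with $k^{(q)}=0$ for $q<-2$. For a 1-form $G$, the components $G_v,G_j,G_u$ are denoted $G^{(-1)},G^{(0)},G^{(1)}$.

### 2.2. The linearized operator

Let $\Box=\nabla^\mu\nabla_\mu$, and let
$$
(Pk)_{\mu\nu}=\Box k_{\mu\nu}+2\bar R_{\mu\alpha\nu\beta}k^{\alpha\beta}
$$
be minus the Lichnerowicz Laplacian. Since $\bar g$ is Ricci flat, $P$ commutes with trace reversal and satisfies
$$
\operatorname{div}Pk=\Box\operatorname{div}k. \tag{2.5}
$$
Introduce the transport operators $T_0=\partial_u+2r/u$ and $T_1=T_0+\chi$. The second acts on $\mathbb R^2$-valued functions.

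**Lemma 2.1.** *On functions, $\Box f=u^{-r}(-2\partial_u\partial_v+E_iE_i)(u^rf)$. On tensors,*
$$
(Pk)^{(q)}=\Box\big(k^{(q)}\big)+u^{-1}M_q^iE_ik^{(q-1)}+u^{-2}M_qk^{(q-2)}, \tag{2.6}
$$
$$
(\Box G)_v=\Box(G_v),\qquad(\Box G)_j=\Box(G_j)-2\chi_{ij}E_iG_v. \tag{2.7}
$$
*The matrices $M_q^i,M_q$ depend only on $u$ and are bounded together with all their $u\partial_u$-derivatives. Moreover,*
$$
\begin{aligned}
(\operatorname{div}k)_v&=-T_0k_{vv}-\partial_vk_{uv}+E_ik_{vi},\\
(\operatorname{div}k)_j&=-(T_1k^{(-1)})_j-\partial_vk_{uj}+E_ik_{ij},\\
(\operatorname{div}k)_u&=-T_0k_{uv}-\partial_vk_{uu}+E_ik_{ui}-\chi_{ij}k_{ij}.
\end{aligned} \tag{2.8}
$$

*Proof.* By (2.3), $\nabla_{\partial_u}$ and $\nabla_{\partial_v}$ act componentwise, while $\nabla_{E_i}=E_i+\Gamma_i$. Here $(\Gamma_ik)^{(q)}$ is a linear combination of the entries of $k^{(q-1)}$, with coefficients linear in $\chi$. Since $\operatorname{tr}\chi=2r/u$,
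$$
\Box=-2\partial_u\partial_v-\tfrac{2r}{u}\partial_v+E_iE_i+2\Gamma_iE_i+\Gamma_i\Gamma_i .
$$
By (2.4), the curvature term in $(Pk)^{(q)}$ involves only $k^{(q-2)}$. This gives the scalar formula, (2.6) and (2.7). Formula (2.8) follows by inserting (2.3) into $-\nabla_uk_{v\mu}-\nabla_vk_{u\mu}+\nabla_ik_{i\mu}$. ∎

### 2.3. Wave gauge and the perturbation equations

Write $g=\bar g+h$ and $k=h-\frac12(\operatorname{tr}_{\bar g}h)\bar g$. The norms of $h$ and $k$ are equivalent. We impose the wave gauge relative to $\bar g$,
$$
g^{\alpha\beta}\big(\nabla_\alpha h_{\beta\mu}-\tfrac12\nabla_\mu h_{\alpha\beta}\big)=0. \tag{2.9}
$$
The vacuum equations then take the standard form
$$
g^{\alpha\beta}\nabla_\alpha\nabla_\beta h_{\mu\nu}+2\bar R_{\mu\alpha\nu\beta}h^{\alpha\beta}=\nabla h*\nabla h+\bar R*h*h, \tag{2.10}
$$
where $*$ denotes products whose coefficients are smooth functions of $h$.

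Let $U=(h,X_0h,\dots,X_3h)$. After multiplication by $t^2$, equation (2.10) is autonomous in the invariant frame:
$$
X_0^2h=\Delta h+b^a(h)X_aX_0h+c^{ab}(h)X_aX_bh+f(U). \tag{2.11}
$$
Here $\Delta=-X_a^*X_a$, with adjoints taken in $L^2(dV)$. The coefficients $b^a$ and $c^{ab}=c^{ba}$ are scalar. They and $f$ are smooth near the origin and vanish there. Equations (2.9) and (2.10) also give
$$
t^2Pk=U*XU+U*U,\qquad t\operatorname{div}k=U*U. \tag{2.12}
$$

We use the classical local theory in the following form (see [16]). Let $(\bar\gamma,\bar K)$ be the data of $\bar g$ on $\Sigma_0$, and let $(\gamma,K)$ be smooth vacuum data with
$$
\epsilon:=\|\gamma-\bar\gamma\|_{H^N}+\|K-\bar K\|_{H^{N-1}} \tag{2.13}
$$
small, where $N\ge6$. Choose lapse one and shift zero on $\Sigma_0$, and determine their time derivatives from (2.9). Then (2.11) has a unique smooth solution on $0\le\tau\le1$, with $\|h(\tau)\|_N\lesssim\epsilon$. It continues as long as $|h|$ stays small and $\|U\|_{H^{N-1}}$ stays bounded. Wherever it exists, it satisfies (2.9) and $\operatorname{Ric}(g)=0$. On our noncompact slices these statements follow from their local versions by homogeneity and finite speed of propagation.

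## 3. Analytic tools

In this section $\lambda_-\ge\frac12$.

### 3.1. An algebra of weights

Following the usual treatment of fields on a plane wave [12], we take the Fourier transform in $y$ and set $\hat f=u^r\mathcal F_yf$. Fix a frequency $p\ne0$ and define
$$
\rho=|u^{-A^T}p|,\qquad\omega=t\rho,\qquad D_u=u\partial_u=\tfrac12(\partial_\tau+\partial_x),\qquad D_v=v\partial_v=\tfrac12(\partial_\tau-\partial_x).
$$
We keep the same letters for the transformed operators. Thus $E_i$ is multiplication by $\sqrt{-1}\,(u^{-\Omega}u^{-A^T}p)_i$, and
$$
uT_0=D_u+r,\qquad uT_1=D_u+r+u\chi,\qquad -t^2\Box=\mathcal L:=4D_uD_v+\omega^2 .
$$
All constants below are independent of $p$.

Let $\mathcal D$ be the space of smooth functions on $\{\tau\le\tau_*\}$ whose support is a compact subset of $\{0<\tau\le\tau_*\}$. The set $\{u\ge u_0,\ v\ge v_0,\ \tau\le\tau_*\}$ is compact for $u_0,v_0>0$. Solving forward in time therefore shows that $T_0$, $T_1$ and $\mathcal L$ are bijections on $\mathcal D$.

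A *weight* is a function $w=Cu^av^b\rho^c$ with $C>0$ and $a,b,c\in\mathbb R$. Its indices are
$$
\alpha(w)=a+\max(-c\lambda_-,-c\lambda_+),\qquad\beta(w)=b.
$$
We call $w$ *admissible* if both indices are negative. Bounds for the matrix exponential give, for every $\varepsilon>0$,
$$
w(u',v)\lesssim_\varepsilon(u'/u)^{\alpha(w)+\varepsilon}\,w(u,v)\qquad(u'\ge u). \tag{3.1}
$$
The index $\alpha$ is subadditive under products. For $s\ge0$,
$$
\alpha(\omega^s)=s(\tfrac12-\lambda_-)\le0,\qquad\alpha(\omega^{-s})=s(\lambda_+-\tfrac12). \tag{3.2}
$$

For $\psi\in\mathcal D$ define
$$
|\psi|_{w,n}=\sum_{l_0+l_1+l_2\le n}\big\|w\,\omega^{l_0}D_u^{l_1}D_v^{l_2}\psi\big\|_{L^2(d\tau\,dx)} .
$$
We use two rules without further comment.

- If $\zeta$ and all its $D_u,D_v$-derivatives are $O(w')$, then $|\zeta\psi|_{w,n}\lesssim|\psi|_{ww',n}$. This applies to $\zeta=w'$, to $E_i$ with $w'=\rho$, and to $\chi$ with $w'=u^{-1}$.
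- For $s\ge0$, we have $|\psi|_{\omega^sw,n}\lesssim|\psi|_{w,n+\lceil s\rceil}$.

### 3.2. Transport estimates

**Lemma 3.1.** *Let $\psi\in\mathcal D$ and $n\ge0$.*

1. *If $\alpha(w)<0$, then $|\psi|_{w,0}\lesssim|D_u\psi|_{w,0}$. If $\beta(w)<0$, then $|\psi|_{w,0}\lesssim|D_v\psi|_{w,0}$.*
2. *If $\alpha(w)<r$, then $|\psi|_{w,n}\lesssim|T_0\psi|_{uw,n}$.*
3. *If $\alpha(w)<r+\lambda_-$, then $|\psi|_{w,n}\lesssim|T_1\psi|_{uw,n}$.*

*Proof.* The propagators of $D_u$, $uT_0$ and $uT_1$ from $u$ to $u'\ge u$ are
$$
1,\qquad(u'/u)^{-r},\qquad(u'/u)^{-r}\,(u')^{-\Omega}(u'/u)^{-A^T}u^{\Omega}.
$$
By (3.1) and the respective hypothesis, each is $O((u'/u)^{-c})$ for some $c>0$ after multiplication by $w(u',v)/w(u,v)$. Duhamel's formula and Young's inequality in $\log u$ give the estimates with $n=0$. The argument for $D_v$ is the same.

For $n>0$ in parts 2 and 3, apply the case $n=0$ to $D_v^{l_2}\psi$ with the weight $\omega^{l_0}w$. This is allowed by (3.2). The $D_u$-derivatives are then obtained inductively from the equation. ∎

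### 3.3. The scalar wave estimate

**Proposition 3.2.** *If $w$ is admissible, then $|\psi|_{w,n+1}\lesssim|\mathcal L\psi|_{w,n}$ for all $\psi\in\mathcal D$ and $n\ge0$.*

*Proof.* We begin with $n=0$. With the integrals taken at fixed $v$, set
$$
m_1=\omega^{-2}\int_u^\infty w^2\omega^2\,\frac{du'}{u'},\qquad m_2=\int_u^\infty w^2\,\frac{du'}{u'} .
$$
Both are comparable to $w^2$. The upper bounds follow from (3.1) and (3.2). The lower bounds hold because $D_u\log w$ and $D_u\log\omega$ are bounded. Writing $\beta=\beta(w)$, we have
$$
D_vm_1=2\beta m_1,\quad D_u(m_1\omega^2)=-w^2\omega^2,\quad D_um_2=-w^2,\quad D_v(m_2\omega^2)=(2\beta+1)m_2\omega^2 .
$$
We integrate by parts. The boundary terms at $\tau=\tau_*$ are nonnegative, so
$$
\operatorname{Re}\int m_1\,\mathcal L\psi\,\overline{D_u\psi}\ \ge\ \int 4|\beta|m_1|D_u\psi|^2+\tfrac12w^2\omega^2|\psi|^2,
$$
$$
\operatorname{Re}\int m_2\,\mathcal L\psi\,\overline{D_v\psi}\ \ge\ \int 2w^2|D_v\psi|^2-(\beta+\tfrac12)m_2\omega^2|\psi|^2 .
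$$
By Cauchy–Schwarz, the first inequality controls $D_u\psi$ and $\omega\psi$, and the second then controls $D_v\psi$. Lemma 3.1 controls $\psi$ itself.

Now assume the estimate at level $n$ for all admissible weights. Put $z=u\rho^2$, so that $\omega^2=2vz$. Then
$$
\mathcal L(z^{-1}D_u\psi)=D_u(z^{-1}\mathcal L\psi),\qquad\mathcal LD_v\psi=D_v\mathcal L\psi-\omega^2\psi .
$$
Since $\alpha(z)=1-2\lambda_-\le0$, the weight $zw$ is admissible. The first identity therefore gives $|D_u\psi|_{w,n+1}\lesssim|\mathcal L\psi|_{w,n+1}$. The relation $\omega^2\psi=\mathcal L\psi-4D_vD_u\psi$ gives the same bound for $|\omega^2\psi|_{w,n}$. The second identity then gives it for $|D_v\psi|_{w,n+1}$.

Every term of order $n+2$ contains $D_u$, $D_v$ or $\omega^2$. This completes the induction. ∎

## 4. The linearized problem

In Sections 4.1 and 4.2 we assume $\lambda_-\ge\frac12$. We let $k$ be any smooth symmetric 2-tensor with compact support in $\{0<\tau\le\tau_*\}$, and we set
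$$
F=Pk,\qquad G=\operatorname{div}k.
$$
By density, the estimates extend to tensors that vanish near $\tau=0$ and have enough square-integrable derivatives.

For $\delta\in\mathbb R$ define the weights $w_q=t^{\delta-1}e^{qx}$. They satisfy
$$
\alpha(w_q)=\tfrac{\delta-1+q}2,\qquad\beta(w_q)=\tfrac{\delta-1-q}2,\qquad uw_q=tw_{q+1},\qquad2vw_q=tw_{q-1}. \tag{4.1}
$$
We have $\partial_u=\frac12e^{-x}t^{-1}(X_0+X_3)$ and $\partial_v=e^xt^{-1}(X_0-X_3)$. Plancherel's theorem therefore gives
$$
\|k\|_{\delta,n}^2\simeq\sum_q\int_{\mathbb R^2}\big|\hat k^{(q)}\big|_{w_q,n}^2\,dp, \tag{4.2}
$$
and likewise for 1-forms. In Sections 4.1 and 4.2 we work at a fixed $p$ and omit the hats.

### 4.1. An estimate without loss of derivatives

**Lemma 4.1.** *If $ww_q$ is admissible, then*
$$
|k^{(q)}|_{ww_q,n+1}\lesssim|F^{(q)}|_{t^2ww_q,n}+|k^{(q-1)}|_{ww_{q-1},n+1}+|k^{(q-2)}|_{ww_{q-2},n}.
$$
*Only the $q$-th equation of (2.6) is used.*

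*Proof.* Multiply that equation by $t^2$ and apply Proposition 3.2. By (4.1), $t^2u^{-1}\rho\,w_q=\omega w_{q-1}$ and $t^2u^{-2}w_q=w_{q-2}$. ∎

**Proposition 4.2.** *If $\delta<-1$ and $n\ge0$, then $\|k\|_{\delta,n+1}\lesssim\|t^2Pk\|_{\delta,n}$.*

*Proof.* All five weights $w_q$ are admissible. Apply Lemma 4.1 with $w=1$ for $q=-2,\dots,2$ in turn, and use (4.2). ∎

### 4.2. Decay

Define
$$
\delta_*=\min\Big\{1,\ \frac{1+r-\lambda_+}{\lambda_+}\Big\}. \tag{4.3}
$$
This number is positive because $\lambda_+\le r+\frac12$. It equals $1$ when $\lambda_+=r$.

**Proposition 4.3.** *If $0<\delta<\delta_*$, then*
$$
\|k\|_{\delta,0}\lesssim\|t^2Pk\|_{\delta,4}+\|t\operatorname{div}k\|_{\delta,5}.
$$

*Proof.* Of the five weights $w_q$, only $w_0$ is now admissible. Fix $\sigma\in(\delta,\delta_*)$ and put
$$
\mathcal N=\sum_q|F^{(q)}|_{t^2w_q,4}+\sum_q|G^{(q)}|_{tw_q,5}.
$$
By (4.2), it suffices to show that $|k^{(q)}|_{w_q,0}\lesssim\mathcal N$ for each $q$.

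*Step 1: splitting the source.* By (2.7) and (2.8), the components $j$ and $v$ of (2.5) read
$$
\begin{aligned}
(T_1F^{(-1)})_j&=\partial_v(2\partial_uG_j-F_{uj})+E_iF_{ij}+\rho^2G_j+2\chi_{ij}E_iG_v,\\
T_0F_{vv}&=\partial_v(2\partial_uG_v-F_{uv})+E_iF_{vi}+\rho^2G_v .
\end{aligned}
$$
Define $Y=(Y_j)$, $Z=(Z_j)$, $Y_v$ and $Z_v$, with entries in $\mathcal D$, by
$$
\begin{aligned}
(T_1Y)_j&=2\partial_uG_j-F_{uj}, &(T_1Z)_j&=E_iF_{ij}+\rho^2G_j+2\chi_{ij}E_iG_v,\\
T_0Y_v&=2\partial_uG_v-F_{uv}+E_iY_i,\qquad &T_0Z_v&=E_iZ_i+\rho^2G_v .
\end{aligned}
$$
The operators $T_0,T_1$ are injective on $\mathcal D$ and commute with $\partial_v$. Hence
$$
F_{vj}=\partial_vY_j+Z_j,\qquad F_{vv}=\partial_vY_v+Z_v. \tag{4.4}
$$

The weights in which we estimate these terms satisfy
$$
\begin{gathered}
\alpha(tw_0)=\tfrac\delta2<r,\qquad\alpha(tw_{-1})<0,\\
\alpha(t^2\omega^{-\sigma}w_{-1})=\sigma\lambda_++\tfrac{\delta-\sigma}2<\min\{1,\ r+\lambda_-\},\\
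\alpha(t^2\omega^{-1-\sigma}w_{-2})=(1+\sigma)\lambda_+-1+\tfrac{\delta-\sigma}2<r .
\end{gathered} \tag{4.5}
$$
Here we used (2.1), together with $\sigma<1$ and $\sigma\lambda_+<1+r-\lambda_+\le1$. Lemma 3.1 and (4.1) now give, in order,
$$
\begin{aligned}
|Y|_{tw_0,4}&\lesssim|G^{(0)}|_{tw_0,5}+|F^{(1)}|_{t^2w_1,4},\\
|Y_v|_{tw_{-1},3}&\lesssim|G_v|_{tw_{-1},4}+|F^{(0)}|_{t^2w_0,3}+|Y|_{t\omega w_0,3},\\
|Z|_{t^2\omega^{-\sigma}w_{-1},3}&\lesssim|F^{(0)}|_{t^2\omega^{1-\sigma}w_0,3}+|G^{(0)}|_{t\omega^{2-\sigma}w_0,3}+|G_v|_{t\omega^{1-\sigma}w_{-1},3},\\
|Z_v|_{t^2\omega^{-1-\sigma}w_{-2},3}&\lesssim|Z|_{t^2\omega^{-\sigma}w_{-1},3}+|G_v|_{t\omega^{1-\sigma}w_{-1},3}.
\end{aligned} \tag{4.6}
$$
All four quantities are therefore $O(\mathcal N)$.

*Step 2: nonpositive boost weights.* The equations (2.6) with $q=-2,-1$ form a closed triangular system. It is uniquely solvable in $\mathcal D$, and its coefficients do not depend on $v$. Let $(k'_v,k'_j)$ and $(k''_v,k''_j)$ solve it with sources $(Y_v,Y_j)$ and $(Z_v,Z_j)$, respectively. By (4.4),
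$$
k_{vv}=\partial_vk'_v+k''_v,\qquad k_{vj}=\partial_vk'_j+k''_j. \tag{4.7}
$$

The weights $v^{-1}w_{-2}$ and $v^{-1}w_{-1}$ are admissible, and $t^2v^{-1}w_q=2tw_{q+1}$. Lemma 4.1 with $w=v^{-1}$ and (4.6) give
$$
|k'_v|_{v^{-1}w_{-2},4}+|k'_j|_{v^{-1}w_{-1},4}\lesssim\mathcal N .
$$

The weights $\omega^{-1-\sigma}w_{-2}$ and $\omega^{-\sigma}w_{-1}$ are also admissible. Both have $\beta=(\delta-\sigma)/2<0$. Both have $\alpha<0$ by (4.5), since removing the factor $t^2$ lowers $\alpha$ by one. Lemma 4.1 gives first
$$
|k''_v|_{\omega^{-1-\sigma}w_{-2},4}\lesssim\mathcal N,
$$
and then
$$
|k''_j|_{\omega^{-\sigma}w_{-1},3}\lesssim\mathcal N+|k''_v|_{\omega^{-\sigma}w_{-2},3}\lesssim\mathcal N .
$$

Insert these bounds into (4.7). Then apply Lemma 4.1 once more, with $q=0$, $w=1$ and $n=1$. The result is
$$
|k^{(q)}|_{w_q,2}\lesssim\mathcal N\qquad(q=-2,-1,0). \tag{4.8}
$$

*Step 3: positive boost weights.* The weights $w_1$, $\omega w_1$ and $w_2$ have $\beta<0$. We solve the last two equations of (2.8) for $\partial_vk_{uj}$ and $\partial_vk_{uu}$ and apply part 1 of Lemma 3.1. This gives
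$$
\begin{aligned}
|k^{(1)}|_{w_1,0}+|k^{(1)}|_{\omega w_1,0}&\lesssim|G^{(0)}|_{tw_0,1}+|k^{(-1)}|_{w_{-1},2}+|k^{(0)}|_{w_0,2},\\
|k^{(2)}|_{w_2,0}&\lesssim|G^{(1)}|_{tw_1,0}+|k^{(0)}|_{w_0,1}+|k^{(1)}|_{\omega w_1,0}.
\end{aligned}
$$
Both right-hand sides are $O(\mathcal N)$ by (4.8). ∎

### 4.3. Growth below the threshold

The solutions used here come from the spin-raising construction on plane waves; see [2].

**Proposition 4.4.** *Suppose $\lambda_-<\frac12$. There is a smooth solution $h$ of the linearized vacuum equations, with compactly supported data on $\Sigma_0$, with the following property. For every smooth vector field $W$, some derivative $X^I(h+\mathscr L_W\bar g)$ is unbounded on $\{t\ge1\}$.*

*Proof.* Let $\Box\Phi=0$ with nonzero data in $C_c^\infty(\Sigma_0)$. Let $e\ne0$ be a constant symmetric trace-free $2\times2$ matrix. Define $k$ by $k(\partial_v,\cdot)=0$ and
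$$
k_{ij}=e_{ij}\partial_v^2\Phi,\qquad k_{uj}=e_{ij}E_i\partial_v\Phi,\qquad k_{uu}=e_{ij}(E_iE_j\Phi-\chi_{ij}\partial_v\Phi).
$$
Then $k$ is trace free, and it is divergence free by (2.8). By (2.6), $F=Pk$ has $F^{(q)}=0$ for $q\le0$. The identity $\operatorname{div}F=0$ then gives $\partial_vF_{uj}=0$ and $\partial_v^2F_{uu}=0$. Thus $h=\nabla_{\partial_v}^2k$ solves the linearized vacuum equations.

Its linearized curvature satisfies
$$
\dot R_{vivj}=-\tfrac12e_{ij}\,\phi,\qquad\phi=\partial_v^6\Phi .
$$
This component is gauge invariant, because $\partial_v$ is parallel and annihilates $\bar R$.

Suppose that in some gauge all derivatives $X^I$ of the perturbation are bounded. Then $v^2\phi$ and all its $D_v$-derivatives are bounded on $\{t\ge1\}$. By finite speed of propagation, on the support of $\phi$ in that region we have $u,v\gtrsim1$ and $|y|\lesssim t^C$. Consequently
$$
|\partial_v^m\hat\phi|\le C_m(uv)^{C}v^{-m}\qquad\text{for all }m, \tag{4.9}
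$$
with $C$ independent of $m$.

For $p$ outside one line we have $\rho\ge c_pu^{-\lambda_-}$ when $u\ge1$. Choose such a $p$ with $\hat\Phi(\cdot,p)\not\equiv0$, and put $s=\int_1^u\rho^2\,du'$. Then $s\gtrsim u^{1-2\lambda_-}$ for large $u$.

In the variables $(s,v)$, the function $\hat\Phi$ is a smooth, spatially compactly supported solution of the Klein–Gordon equation $2\partial_s\partial_v\hat\Phi+\hat\Phi=0$. Hence
$$
\hat\phi=\int e^{\mathrm i(\xi v+s/(2\xi))}a(\xi)\,d\xi,
$$
where $a\not\equiv0$ is a Schwartz function vanishing to infinite order at $0$. Choose $\xi_0$ with $a(\xi_0)\ne0$. On the ray $s=2\xi_0^2v$, stationary phase gives, for every $m$,
$$
\partial_v^m\hat\phi=v^{-1/2}\big(c_me^{2\mathrm i\xi_0v}+c_m'e^{-2\mathrm i\xi_0v}\big)+O(v^{-3/2}),\qquad c_m\ne0 .
$$
On this ray $u$ is bounded by a fixed power of $v$. This contradicts (4.9) when $m$ is large. ∎

## 5. The nonlinear problem and the energy hierarchy

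### 5.1. Statement of the stability theorem

**Theorem 5.1.** *Let $A$ satisfy (1.2) with $\lambda_-\ge\frac12$. Let $0<\delta<\delta_*$ and $n\ge0$. There exist $N$, $\epsilon_0>0$ and $C$, depending only on $A,\delta,n$, with the following property.*

*Let $(\gamma,K)$ be smooth vacuum initial data on $\mathbb R^3$ for which the quantity $\epsilon$ in (2.13) is at most $\epsilon_0$. Then the future maximal development of $(\gamma,K)$ is $([1,\infty)\times\mathbb R^3,\ \bar g+h)$, where $h$ satisfies (2.9) and*
$$
\sum_{|I|\le n}\Big(\|X^Ih\|_{L^2(\Sigma_\tau)}+\|X^Ih\|_{L^\infty(\Sigma_\tau)}\Big)\le C\epsilon\,t^{-\delta}. \tag{5.1}
$$
*This development is future causally geodesically complete.*

### 5.2. The growth per derivative and the bootstrap assumption

Let $\xi=(\xi',\xi_3)$ denote the symbols of $X_1,X_2,X_3$. Their nonzero Poisson brackets are $\{\xi_3,\xi_i\}=-(A^T\xi')_i$. Commutation with $X_0$ acts on symbols as the derivation given by
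$$
\dot\xi'=(I-A^T)\xi',\qquad\dot\xi_3=0 .
$$
For a positive definite quadratic form $Q(\xi)$, put
$$
\nu=\max_{|\xi|=1}\frac{\dot Q+\frac12\big|\{Q,|\xi|^2\}\big|}{2Q}\ \ge0. \tag{5.2}
$$

**Lemma 5.2.** *The form $Q$ can be chosen so that $\nu<\delta_*$.*

The proof is in Appendix A.1. Fix such a $Q$. Increasing $\delta$ or $n$ strengthens Theorem 5.1, so we may assume
$$
\nu<\delta<\delta_*,\qquad n\ge6 .
$$
By the Sobolev inequality it suffices to prove the $L^2$ part of (5.1).

Our bootstrap assumption is that the solution exists on $[0,\tau_*]$, with $\tau_*\ge1$, and satisfies
$$
\|h(\tau)\|_n\le\epsilon^{1/2}e^{-\delta\tau}. \tag{BA}
$$
For small $\epsilon$ this holds with $\tau_*=1$. It implies $|U|+|XU|\lesssim\epsilon^{1/2}e^{-\delta\tau}$.

### 5.3. Controlling the nonlinearity

**Lemma 5.3.** *Under (BA), for every $l\ge0$,*
$$
\|h(\tau)\|_{l+1}\simeq\|U(\tau)\|_{H^l},
$$
$$
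\|t^2Pk(\tau)\|_l+\|t\operatorname{div}k(\tau)\|_{l+1}\lesssim\epsilon^{1/2}e^{-\delta\tau}\|h(\tau)\|_{l+2}.
$$

*Proof.* Equation (2.11) and the bracket relations give a system
$$
X_0U=B^a(U)X_aU+B(U),\qquad B(0)=0 .
$$
By induction, $X^IU$ is a sum of terms $\zeta(U)\,X^{I_1}U\cdots X^{I_s}U$. Here $\zeta$ is smooth, $s\ge1$, the words $I_1,\dots,I_s$ are spatial, and their total length is at most $|I|$. The Gagliardo–Nirenberg inequality bounds such a term in $L^2$ by $C\|U\|_{L^\infty}^{s-1}\|U\|_{H^{|I|}}$. This proves the first claim.

Differentiating (2.12) produces terms of the same form, with $s\ge2$ and total length at most $l+1$. This proves the second claim. ∎

### 5.4. The top-order energy

**Proposition 5.4.** *There is a constant $C_0$, depending only on $A$ and $Q$, such that the following holds for every $N\ge6$. If (BA) holds and $\epsilon$ is sufficiently small depending on $N$, then*
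$$
\|h(\tau)\|_N\lesssim_N\epsilon\,e^{(N\nu+C_0)\tau}\qquad(0\le\tau\le\tau_*).
$$

*Proof.* Put $m=N-1$ and $\pi=X_0h$. Choose constant linear combinations $L_1,L_2,L_3$ of the $X_a$ whose symbols have sum of squares $Q$. Define
$$
\mathcal E=\sum_{|I|=m}\int\Big(|L^I\pi|^2+(\delta^{ab}+c^{ab})X_aL^Ih\cdot X_bL^Ih\Big)dV,
$$
$$
\mathcal E_*=\int\Big(|h|^2+|\pi|^2+(\delta^{ab}+c^{ab})X_ah\cdot X_bh\Big)dV .
$$
By interpolation, $\mathcal E+\mathcal E_*\simeq_m\|U\|_{H^m}^2$. The basic energy estimate for (2.11) gives $\mathcal E_*'\le C_1\mathcal E_*$. Here and below $C_1$ is independent of $m$.

Call a term an *error* if it is bounded by
$$
C_m\|U\|_{H^m}\|U\|_{H^{m-1}}+C_m\epsilon^{1/2}\|U\|_{H^m}^2 .
$$
We differentiate $\mathcal E$ using (2.11); the usual regularization justifies the computation. Three kinds of terms are immediate.

- The measure satisfies $\partial_\tau dV=(2r-2)\,dV$, so its contribution is nonpositive.
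- The terms involving $b^a$, $c^{ab}$ or the nonlinear part of $f$ are errors, by one integration by parts and the Moser estimates.
- The linear part of $f$ has constant coefficients. It contributes at most $C_1\mathcal E$ plus errors.

To treat the remaining terms, set
$$
\Lambda=\sum_{|I|=m}(L^I)^*L^I,\qquad\widetilde\Lambda=-\sum_{|I|=m}(L^I)^*\Delta L^I .
$$
These symmetric operators have principal symbols $Q^m$ and $Q^m|\xi|^2$. The remaining terms are
$$
\langle[X_0,\Lambda]\pi,\pi\rangle+\langle[X_0,\widetilde\Lambda]h,h\rangle+2\langle(\widetilde\Lambda+\Lambda\Delta)h,\pi\rangle. \tag{5.3}
$$

The operator $2\widetilde\Lambda+\Lambda\Delta+\Delta\Lambda$ is real, scalar and symmetric, and has order at most $2m+1$. Such an operator cannot have odd order, so its order is at most $2m$. Up to an error, the last term in (5.3) is therefore $\langle[\Lambda,\Delta]h,\pi\rangle$.

The commutators $[X_0,\Lambda]$ and $[X_0,\widetilde\Lambda]$ have principal symbols
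$$
mQ^{m-1}\dot Q\qquad\text{and}\qquad mQ^{m-1}\dot Q\,|\xi|^2+2Q^m\,\xi\cdot\dot\xi .
$$
The principal symbol of $[\Lambda,\Delta]$ has modulus $mQ^{m-1}|\{Q,|\xi|^2\}|$. Also $\xi\cdot\dot\xi\le|\xi|^2$, because $S\ge0$. By (5.2), the principal symbol of (5.3), as a Hermitian form in $(\pi,h)$, is at most
$$
(2m\nu+2)\,Q^m\big(|\pi|^2+|\xi|^2|h|^2\big).
$$
Gårding's inequality now bounds (5.3) by $(2m\nu+3)\mathcal E$ plus errors.

By interpolation, and for small $\epsilon$, the sum of all errors is at most $\mathcal E+M\mathcal E_*$ for some $M=M(m)\ge1$. Hence
$$
(\mathcal E+M\mathcal E_*)'\le(2m\nu+C_1+4)(\mathcal E+M\mathcal E_*).
$$
Grönwall's inequality and Lemma 5.3 finish the proof. ∎

## 6. Closing the bootstrap

### 6.1. Choice of constants

We choose, in this order:

- a number $\delta'$ with $\delta<\delta'<\min\{\delta_*,2\delta\}$;
- an integer $J>n+1$ so large that $\vartheta=(n+1)/J$ satisfies $(1-\vartheta)\delta'-2\vartheta\ge\delta$;
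- an integer $N>J$ with $(N-J)\delta\ge N\nu+C_0$.

The last choice is possible because $\nu<\delta$. From now on constants may depend on these numbers.

Let $\theta(\tau)$ be smooth, equal to $0$ for $\tau\le\frac12$ and to $1$ for $\tau\ge1$. We apply the estimates of Section 4 to $\theta k$. The terms created by the cutoff are supported in $\tau\le1$, where they are $O(\epsilon)$ by the local theory.

### 6.2. Descent from the top order

For $J\le l\le N$ set
$$
\delta_l=-\max\{2,\ N\nu+C_0+1-(N-l)\delta\}.
$$
Then $\delta_J=-2$ and $\delta_l-\delta\le\delta_{l+1}$. Proposition 5.4 gives $\|h\|_{\delta_N,N}\lesssim\epsilon$. For $l<N$, Proposition 4.2 and Lemma 5.3 give
$$
\|h\|_{\delta_l,l}\lesssim\epsilon+\|t^2Pk\|_{\delta_l,l-1}\lesssim\epsilon+\|h\|_{\delta_l-\delta,l+1}\le\epsilon+\|h\|_{\delta_{l+1},l+1}.
$$
After $N-J$ steps we obtain
$$
\|h\|_{-2,J}\lesssim\epsilon. \tag{6.1}
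$$

### 6.3. Recovering the decay

Proposition 4.3, Lemma 5.3 and (BA) give
$$
\|h\|_{\delta',0}\lesssim\epsilon+\epsilon^{1/2}\|h\|_{\delta'-\delta,6}\lesssim\epsilon+\epsilon\Big(\int_0^\infty e^{2(\delta'-2\delta)\tau}d\tau\Big)^{1/2}\lesssim\epsilon. \tag{6.2}
$$

Cover $[0,\tau_*]$ by unit subintervals with bounded overlap. Interpolate between orders $0$ and $J$ on each of the corresponding slabs, and sum using Hölder's inequality. By the choice of $J$, (6.1) and (6.2) yield
$$
\|h\|_{\delta,n+1}\lesssim\|h\|_{\delta',0}^{1-\vartheta}\,\|h\|_{-2,J}^{\vartheta}\lesssim\epsilon .
$$
The Sobolev inequality in $\tau$ then gives
$$
\|h(\tau)\|_n\le C\epsilon\,e^{-\delta\tau}\qquad(0\le\tau\le\tau_*).
$$

For small $\epsilon$ this improves (BA) by a factor of two. Proposition 5.4 keeps the top norm finite on bounded intervals. By continuity, the solution exists for all $\tau\ge0$ and satisfies (5.1).

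### 6.4. Geodesic completeness

Since $h$ is small, the orthonormal components of a future-directed $g$-causal vector $Z$ are $O(Z(t))$. The slices are complete, so $t\to\infty$ along every future-inextendible causal curve. For the same reason every past-inextendible causal curve reaches $\Sigma_0$.

For $\bar g$, the Hessian of $t$ is minus the second fundamental form of the slices. That form equals $t^{-1}(S\oplus1)$, which is nonnegative by (2.1). By (5.1), the connections of $g$ and $\bar g$ differ by $O(\epsilon t^{-1-\delta})$. Along an affinely parametrized future-directed causal geodesic we therefore have
$$
\ddot t\le C\epsilon\,t^{-1-\delta}\,\dot t^{\,2},\qquad\text{that is,}\qquad\frac{d}{dt}\log\dot t\le C\epsilon\,t^{-1-\delta}.
$$
Hence $\dot t$ is bounded, and the affine parameter tends to infinity with $t$.

Finally, every point to the future of $\Sigma_0$ in the maximal development lies on a timelike geodesic issuing from $\Sigma_0$. These geodesics are future complete in the spacetime just constructed, so that spacetime is the whole future development. This proves Theorem 5.1. ∎

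## Appendix A. Supporting computations

### A.1. Proof of Lemma 5.2

*The case $r>\frac12$.* Take $Q=|\xi|^2$. Then $\nu=1-r+d<1$, and it remains to show that $\lambda_+(1+\nu)<1+r$.

Put $z=r-\frac12$, so that $d^2=\frac14-z^2$. By (2.1), $\lambda_+\le\frac12+2z$. Hence
$$
\lambda_+(1+\nu)-(1+r)\le-\tfrac34+\big(\tfrac32z-2z^2\big)+d\big(\tfrac12+2z\big).
$$
We have $\frac32z-2z^2\le\frac9{32}$, and
$$
d\big(\tfrac12+2z\big)\le\tfrac32d^2+\tfrac16\big(\tfrac12+2z\big)^2=\tfrac5{12}+\tfrac13z-\tfrac56z^2\le\tfrac9{20}.
$$
The claim follows because $\frac9{32}+\frac9{20}<\frac34$.

*The case $r=\frac12$.* Here $\lambda_\pm=\frac12$, $\delta_*=1$ and $|\kappa|\ge\frac12$. After a rotation of $y$ we may assume $S=\operatorname{diag}(0,1)$. Then $\dot\xi_1=\xi_1+\kappa\xi_2$ and $\dot\xi_2=-\kappa\xi_1$.

Take $Q=|\xi|^2+\varepsilon\xi_1\xi_2$. On the unit sphere,
$$
\dot Q=2\xi_1^2+\varepsilon(\xi_1\xi_2+\kappa\xi_2^2-\kappa\xi_1^2),\qquad\{Q,|\xi|^2\}=O(|\varepsilon\xi_3|).
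$$
The quotient in (5.2) is therefore
$$
1-\xi_2^2-\xi_3^2-\tfrac12\varepsilon\kappa+O\big(|\varepsilon|(|\xi_2|+|\xi_3|)+\varepsilon^2\big)\ \le\ 1-\tfrac12\varepsilon\kappa+O(\varepsilon^2).
$$
This is less than $1$ when $\varepsilon$ is small and has the sign of $\kappa$. ∎

### A.2. Solutions of the constraint equations

We use the linearized form of the Lichnerowicz–York conformal method.

**Proposition A.1.** *Suppose $\lambda_-\ge\frac12$ and $N\ge4$. Let $(\dot\gamma,\dot K)\in H^N\times H^{N-1}$ be a smooth solution of the linearized constraints at $(\bar\gamma,\bar K)$. Then for small $s$ there are smooth vacuum data*
$$
(\gamma_s,K_s)=(\bar\gamma,\bar K)+s(\dot\gamma,\dot K)+O(s^2)\qquad\text{in }H^N\times H^{N-1}.
$$

*Proof.* For a vector field $W=W_aX_a$ on $\Sigma_0$, let $\Pi=\frac12\mathscr L_W\bar\gamma$, and let $\mathcal KW$ be its trace-free part. We first prove
$$
\|W\|_{L^2}\lesssim\|\mathcal KW\|_{L^2}. \tag{A.1}
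$$
The bracket relations give
$$
\Pi_{33}=X_3W_3,\qquad\Pi_{ij}=S_{ij}W_3+X_{(i}W_{j)},\qquad2\Pi_{3i}=X_iW_3+X_3W_i-A_{ij}W_j .
$$
Take the ordinary Fourier transform in $y$. Let $e_\parallel$ and $e_\perp$ be unit vectors parallel and orthogonal to $e^{-xA^T}p$. Differences of diagonal entries of $\Pi$ are controlled by $\mathcal KW$, and
$$
\Pi_{33}-\Pi(e_\perp,e_\perp)=\partial_xW_3-S(e_\perp,e_\perp)W_3 .
$$
Multiply by $-\overline{W_3}\,e^{2rx}$, integrate, and take real parts. Since $r+S\ge\frac12$, this bounds $W_3$ by $\mathcal KW$ in $L^2$.

Next, $\Pi(e_\parallel,e_\parallel)-\Pi(e_\perp,e_\perp)$ is the transform of $X_iW_i$, up to a bounded multiple of that of $W_3$. So $X_iW_i$ is bounded in the same way. The identity
$$
-2\int\Pi_{3i}W_i\,dV=\int\big(W_3\,X_iW_i+rW_iW_i+S_{ij}W_iW_j\big)dV
$$
then bounds $W_1$ and $W_2$. This proves (A.1).

Thus $-\operatorname{div}\mathcal K$ is elliptic, symmetric and strictly positive on a homogeneous manifold. It is therefore an isomorphism $H^N\to H^{N-2}$. The same is true of $-\Delta+|\bar K|^2$.

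Let $\bar K_0$ be the trace-free part of $\bar K$, and set
$$
\mathcal R(\varphi,W)=\Big(2\varphi\bar\gamma,\ \ \tfrac23\varphi(\operatorname{tr}\bar K)\bar\gamma-\varphi\bar K_0+\mathcal KW\Big).
$$
The mean curvature $\operatorname{tr}\bar K$ is constant. Hence the linearized Hamiltonian and momentum constraints map $\mathcal R(\varphi,W)$ to
$$
\Big(4(-\Delta+|\bar K|^2)\varphi-2\bar K_0\cdot\mathcal KW,\ \ \operatorname{div}\mathcal KW\Big).
$$
This triangular map is an isomorphism $H^N\to H^{N-2}$.

The implicit function theorem now gives $(\varphi_s,W_s)=O(s^2)$ such that $(\bar\gamma,\bar K)+s(\dot\gamma,\dot K)+\mathcal R(\varphi_s,W_s)$ satisfies the constraints. The pair $(\varphi_s,W_s)$ solves an elliptic system with smooth coefficients, so it is smooth. ∎

The construction at the start of the proof of Proposition 4.4 works for every $A$. It supplies compactly supported linearized data that are not pure gauge and depend on arbitrary functions of all three spatial variables.

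## Appendix B. List of symbols

| Symbol | Meaning | Location |
|---|---|---|
| $A,S,r,\lambda_\pm$ | parameters of the background | §1.1 |
| $\Omega,\kappa,d$ | derived parameters | §2.1 |
| $X_\mu$; $E_i,\chi$ | invariant frame; null frame and its connection | §2.1 |
| $\Vert\cdot\Vert_n$, $\Vert\cdot\Vert_{\delta,n}$ | slice and spacetime norms | §2.1 |
| $P,T_0,T_1$ | linearized and transport operators | §2.2 |
| $h,k,U$ | perturbation, its trace reverse, its first jet | §2.3 |
| $\rho,\omega,\alpha,\beta,\lvert\cdot\rvert_{w,n}$ | frequencies, indices and norms at fixed $p$ | §3.1 |
| $w_q$; $\delta_*$ | component weights; limiting decay rate | (4.1); (4.3) |
| $Q,\nu$ | commutator symbol; growth per derivative | (5.2) |
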